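\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite,algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Maj}{\operatorname{Maj}}
\newcommand{\Transfer}{\textnormal{\textsc{Transfer}}}
\newcommand{\Calibrate}{\textnormal{\textsc{Calibrate}}}
\newcommand{\Post}{\textnormal{\textsc{Post}}}
\newcommand{\Rough}{\textnormal{\textsc{Rough}}}
\newcommand{\Merge}{\textnormal{\textsc{Merge}}}
\newcommand{\Inner}{\textnormal{\textsc{Inner}}}
\newcommand{\Share}{\textnormal{\textsc{Share}}}

\begin{document}
\sloppy
\title{Error-Free Interactive Consistency with Optimal Resilience and Near-Quadratic Communication}
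\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Interactive consistency (IC) is the problem in which each of $n$ processors holds an $\ell$-bit message, up to $t$ processors are dishonest, and the honest ones must agree on a vector of $n$ messages that is correct at every honest position. An error-free IC protocol needs $n\ge 3t+1$ processors, $t+1$ rounds and $\Omega(n^2\ell)$ bits. At $n=3t+1$, however, the known error-free protocols send at least on the order of $n^3$ bits, even for $\ell=1$. Subcubic protocols have required cryptography or a loss in resilience.

We give a {\bf c}oded {\bf l}ow-communication {\bf IC} protocol, called CLIC, that works whenever $n\ge 3t+1$, takes $O(t)$ rounds, and sends
\[ O(n^2\ell+nt\log t+t^2\log^3 t) \]
bits. CLIC is deterministic, error free and secure against a computationally unbounded adversary. Its communication is asymptotically optimal when $\ell\ge\log^3t$, and is always within a factor $O(\log^3 t)$ of optimal. Hence, for $\ell=n^\alpha$, the optimal communication complexity exponent of IC is $2+\alpha$. The protocol also solves a large batch of binary Byzantine agreement instances with $O(n+t\log t)$ bits per instance, although a single instance needs $\Omega(nt)$ bits. The main idea is to use the coded agreement of Chen's COOL protocol to build a public board on which all honest processors agree exactly, but which may misquote a few of them. Such a board suffices to raise the resilience of a committee-based protocol from a small constant fraction to exactly $t<n/3$. We extend the result to all solvable validity conditions and to convex agreement in spaces of Helly number two.
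\end{abstract}

\section{Introduction}

Interactive consistency (IC), also known as parallel broadcast, is the problem with which Pease, Shostak and Lamport began the study of Byzantine faults in 1980 \cite{PSL}. Each of $n$ processors has an $\ell$-bit message, and at most $t$ processors are dishonest. Every honest processor must output a vector of $n$ messages (\emph{termination}). These vectors must be equal (\emph{consistency}), and the entry of each honest processor must be its own message (\emph{validity}). IC is what is needed to run, over point-to-point links, one round of a protocol in which everybody broadcasts. It is also complete for agreement: every solvable agreement problem reduces to it \cite{All}.

The resilience, round complexity and communication complexity of an error-free IC protocol obey the bounds
\[
n\ge 3t+1\ \ \text{\cite{PSL}},\qquad \text{rounds}\ge t+1\ \ \text{\cite{FL}},\qquad \text{bits}\ge n(n-1)\ell .
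\]
The last bound holds because every processor has to learn all the other messages (see Section~\ref{sec:model}). For one-bit messages and $t=\Theta(n)$ it is of the same order as the $\Omega(nt)$ bound of Dolev and Reischuk for a \emph{single} broadcast \cite{DR}. This leaves a basic question: do $n$ simultaneous broadcasts cost about as much as one, or about $n$ times as much?

\begin{table}[t]
\centering\small
\caption{Synchronous IC protocols for $t=\Theta(n)$. Here $\kappa$ is a security parameter and $\gamma>0$ is a constant.}
\label{tb:comp}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|}
\hline
Protocol & resilience & communication & error free & requires\\ \hline
$n\ell$ copies of \cite{BGP,CW} & $n>3t$ & $O(n^3\ell)$ & yes & --\\ \hline
$n$ copies of COOL \cite{Chen} & $n>3t$ & $O(n^2\ell+n^3\log n)$ & yes & --\\ \hline
\cite{AC} & $n>3t$ & $O(n^2\ell+n^3\log^2n)$ expected & yes & coins, private links\\ \hline
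\cite{Dare} & $n>2t$ & $O(n^2\ell+n^2\kappa)$ & no & threshold signatures\\ \hline
\cite{GLLY} & $n>2t$ & $n^2\ell\cdot\mathrm{poly}(\kappa,\log n)$ & no & coins, signatures\\ \hline
\cite{DGP} & $n>(3+\gamma)t$ & $O(n^2(\ell+\kappa)\log n)$ & no & hashing\\ \hline
{\bf CLIC} & $n>3t$ & $O(n^2\ell+n^2\log^3n)$ & yes & --\\ \hline
\end{tabular}
\end{table}

Table~\ref{tb:comp} summarizes what is known. In 1992, Berman, Garay and Perry \cite{BGP} and Coan and Welch \cite{CW} solved one-bit Byzantine agreement (BA) with $O(nt)$ bits, which gives one-bit IC with $O(n^3)$ bits. In 2020, Chen introduced COOL \cite{Chen}, in which processors compare Reed--Solomon symbols in place of whole messages. It solves one $\ell$-bit BA instance with $O(n\ell+nt\log t)$ bits. That work does not treat IC. Running $n$ copies of COOL is the error-free baseline listed in \cite{Valid}, and it is optimal only when $\ell=\Omega(n\log n)$. Randomized protocols with perfect security achieve a constant expected number of rounds \cite{BE,AAPP,AC}, but their communication is still at least cubic. Near-quadratic communication has been reached with signatures \cite{TLP,Dare,GLLY}.

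The closest work is that of Dufay, Ghinea and Paramonov \cite{DGP}, from 2026. As an application of convex agreement, they solve parallel BA instances of total length $L$ with $O(nL\log n+\kappa n^2\log n)$ bits. Without signatures, their protocol uses a collision-resistant hash function and needs $n>(3+\gamma)t$. The margin $\gamma$ is central to their method, which requires most of a family of small committees to be able to run BA internally.

In this work we answer the question above. Up to a polylogarithmic factor, $n$ one-bit broadcasts cost as much as one when $t=\Theta(n)$. This holds at $n=3t+1$, with no error, no randomness and no cryptography. To our knowledge, CLIC is the first subcubic error-free IC protocol with optimal resilience. Compared with the signature-free protocol of \cite{DGP}, it removes the margin $\gamma$, the hash function, and the factor $\log n$ on the term $n^2\ell$. In the notation of \cite{Chen}, let $\alpha$, $\delta$ and $\beta$ be the exponents, to base $n$, of $\ell$, $t$ and the number of bits. The optimal exponent for IC is then
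\begin{equation}\label{eq:exp}
\beta^*(\alpha,\delta)=2+\alpha ,
\end{equation}
whereas the earlier error-free protocols give $\max\{2+\alpha,3\}$ at $n=3t+1$.

CLIC differs from the protocol of \cite{DGP} in that its committees need only an honest \emph{majority}. Such a committee may be unable to agree, but its members can notice a disagreement and complain. Publishing all complaints is itself an IC problem. We break this circle by showing that a relaxed form of IC, in which a small fraction of the honest entries may be wrong, has near-quadratic cost at $n=3t+1$, and that the relaxed form is enough. If few complaints are published, almost all committees have worked. If many are published, a linear number of disputing pairs is removed at once, and this can happen only a constant number of times.

Several ingredients come from earlier work. Coded agreement and the final calibration step are from COOL \cite{Chen}. Recursion on two halves is from \cite{BGP,CW}, and was combined with COOL in \cite{Valid}. Our locking step is a form of graded agreement \cite{FM}, and giving up on a few honest processors is in the spirit of almost-everywhere agreement \cite{DPPU}. Committees acting as virtual processors are due to Bracha \cite{Bracha}. Locating and removing a disputing pair is the player elimination of Hirt, Maurer and Przydatek \cite{HMP}; disjoint accusations are also used, with signatures, in \cite{DW}. Our subroutine \Merge\ is a simplified version of the supernode reduction of \cite{DGP}. The new parts are the relaxed IC protocol, its use to reach the exact threshold, and the coding step that removes the logarithm from the leading term.

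Section~\ref{sec:model} fixes the model and Section~\ref{sec:main} states the results. Section~\ref{sec:code} collects the tools and explains why they do not suffice by themselves. CLIC is described in Section~\ref{sec:clic} and analyzed in Section~\ref{sec:analysis}. Section~\ref{sec:ext} treats other validity conditions, and Section~\ref{sec:concl} concludes. We write $[1:s]$ for $\{1,\dots,s\}$ and $\log$ for $\log_2$.

\section{System models}\label{sec:model}

There are $n$ processors with known indices. They communicate in synchronous rounds over reliable point-to-point links, and a receiver knows who sent each message. The adversary is computationally unbounded, sees everything, and may corrupt processors at any time. We let $\Fc$ be the set of processors that are ever corrupted, and call them dishonest. We assume $|\Fc|\le t$, $n\ge3t+1$ and, to simplify the logarithms, $t\ge2$. All our protocols are deterministic. A protocol is \emph{error free} if it meets its specification whatever messages the dishonest processors send. Its communication complexity is the worst-case number of bits sent by honest processors. A group of processors is \emph{good} if fewer than one third of its members are dishonest.

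We solve IC through a more general problem, \emph{parallel Byzantine agreement} (PBA). There are $m$ instances, of lengths $\ell_1,\dots,\ell_m\ge1$, and $L=\sum_a\ell_a$. Processor $i$ holds $x_i=(x_i[1],\dots,x_i[m])$ with $x_i[a]\in\{0,1\}^{\ell_a}$. The honest processors must terminate with a common vector $y$. Validity applies to each instance separately: if $x_i[a]=\sigma$ for all honest $i$, then $y[a]=\sigma$.

Call a product set $\Vc=\prod_a\Vc_a$ a \emph{box} if each $\Vc_a$ is a singleton or all of $\{0,1\}^{\ell_a}$. Validity says exactly that $y$ lies in every box containing the honest inputs. The \emph{majority} of a list of strings is the string that fills more than half of the list, or the zero string if there is none. For a list of vectors, let $\Maj$ take the majority in each instance separately. For every box $\Vc$,
\begin{equation}\label{eq:maj}
\text{more than half of } z_1,\dots,z_d \text{ lie in }\Vc\quad\Longrightarrow\quad \Maj(z_1,\dots,z_d)\in\Vc .
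\end{equation}

A protocol is \emph{scheduled} if its number of rounds, and the message length on each link in each round, are fixed in advance. A missing message, or one of the wrong length, is read as zeros. A processor that follows the code keeps to the schedule and produces an output whatever it receives. The \emph{cost} is the sum of all the scheduled lengths. Thus a cost bound remains true in a group that is not good, and parallel runs need no message headers. All our subroutines are scheduled. Sending to a group includes sending to oneself if one is a member.

For the bound $n(n-1)\ell$ we use the usual convention that timing is not a free channel. That is, in fault-free executions with a given own input, the bit sequences that a processor can receive form a prefix-free set and determine its output. With uniformly random inputs, each processor then receives at least $(n-1)\ell$ bits on average, and the bound follows by summing. The $\Omega(nt)$ bound of \cite{DR} does not need this convention.

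\section{Main results}\label{sec:main}

All protocols in this section are deterministic and error free, use no cryptography, work whenever $n\ge3t+1$, and take $O(t)$ rounds.

\begin{theorem}[IC problem]\label{thm:ic}
CLIC solves IC on $\ell$-bit messages with $O(n^2\ell+nt\log t+t^2\log^3t)$ bits.
\end{theorem}

This is $O(n^2\ell)$, and hence asymptotically optimal, if $\ell\ge\log^3t$ or if $t\le n/\log^{3/2}n$. It is $O(n^2\ell\log^3t)$ in all cases, which proves \eqref{eq:exp}.

\begin{theorem}[PBA problem]\label{thm:pba}
CLIC solves $m$ BA instances of total length $L$ with $O(nL+tm\log t+nt\log t+t^2\log^3t)$ bits.
\end{theorem}

In particular, $m\ge t\log^2t$ binary instances cost $O(n+t\log t)$ bits each. So the Dolev--Reischuk bound does not add up over instances, even at $n=3t+1$.

A general \emph{agreement problem} assigns a set of admissible outputs to each choice of the honest set and its inputs. The honest processors must agree on an admissible output.

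\begin{theorem}[General validity]\label{thm:all}
Every agreement problem with $\ell$-bit inputs that has a deterministic error-free solution for $(n,t)$ has one with $O(n^2\ell+nt\log t+t^2\log^3t)$ bits.
\end{theorem}

Civit \emph{et al.} \cite{All} proved that $\Omega(t^2)$ messages are necessary unless some fixed output is always admissible. For $t=\Theta(n)$ and constant $\ell$, every solvable problem without such an output therefore has communication complexity between $\Omega(n^2)$ and $O(n^2\log^3n)$.

\begin{theorem}[Convex agreement]\label{thm:ca}
In a finite convexity space with $L$-bit points and Helly number at most two, convex agreement can be solved with $O(nL+tL\log t+nt\log t+t^2\log^3t)$ bits.
\end{theorem}

Theorems~\ref{thm:ic} and~\ref{thm:pba} are proved in Sections~\ref{sec:clic} and~\ref{sec:analysis}. The other two are proved in Section~\ref{sec:ext}, where convex agreement is defined.

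\section{Coding and committees for IC: advantages, issues, and challenges}\label{sec:code}

\subsection{Advantages of using coding}

The benefit of COOL for our purpose is that $s$ processors can agree on $s$ bits for nearly the price of one bit. We use it in the following form.

\begin{fact}[COOL {\cite[Lemmas 1 and 2]{Chen}}]\label{f:cool}
For all $s,B\ge1$ there is a scheduled protocol for $s$ processors with $B$-bit inputs and outputs, of cost $O(sB+s^2\log 2s)$ and with $O(s)$ rounds, with the following property. If the group is good, its honest members output the same string. If moreover they all have the same input, they output that input.
\end{fact}

Here COOL is run with fault bound $\lceil s/3\rceil-1$, and its default output is read as $0^B$. It is scheduled once a slot is reserved for every optional message, in COOL itself and in the one-bit protocol of \cite{BGP} that it calls. Their complexity counts already charge for these messages. For $s\le3$, the first processor just sends its input to the others.

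\subsection{Error correction codes}

We encode a $B$-bit string by the Reed--Solomon code \cite{RS} of length $s$ and dimension $\lceil s/3\rceil$. Its symbols have $O(B/s+\log2s)$ bits. It corrects any $f<s/3$ errors, since $2f+\lceil s/3\rceil\le3\lceil s/3\rceil-2\le s$. A failed decoding returns $0^B$. We use this code in two subroutines, in which each member of a group $\Ac$ starts with a $B$-bit string.

$\Transfer(\Ac,\Rc)$: The $i$th member of $\Ac$ encodes its string with the code of length $|\Ac|$ and sends the $i$th symbol to all of the group $\Rc$. The members of $\Rc$ decode, and then run COOL on the decoded strings.

$\Calibrate(\Ac)$: Each member of $\Ac$ encodes its string with the code of length $n$ and sends the $j$th symbol to processor $j$, for all $j\in[1:n]$. Processor $j$ sends the majority of these symbols to everybody. Everybody decodes.

\begin{lemma}\label{lm:transfer}
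(a) If $\Rc$ is good, its honest members obtain the same string from $\Transfer(\Ac,\Rc)$. If also $\Ac$ is good and all its honest members hold $w$, this string is $w$. For $|\Ac|\le|\Rc|=s$, the cost is $O(sB+s^2\log2s)$ and there are $O(s)$ rounds.

(b) If more than half of the members of $\Ac$ are honest and hold $w$, every honest processor obtains $w$ from $\Calibrate(\Ac)$. The cost is $O(nB+n^2\log n)$ and there are two rounds.
\end{lemma}
\begin{proof}
(a) The first claim is the consistency of COOL. Under the extra hypothesis, fewer than $|\Ac|/3$ symbols are wrong, so all honest members of $\Rc$ enter COOL with $w$. (b) Each honest $j$ sends the $j$th symbol of $w$, so fewer than $n/3$ symbols are wrong. The costs follow from the symbol sizes and Fact~\ref{f:cool}.
\end{proof}

We also need asymptotically good binary codes. Padding gives the exact lengths stated here.

\begin{fact}[\cite{Jus}]\label{f:code}
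There are an integer $c_0$ and a constant $\delta_0\in(0,1)$ such that, for every $k\ge1$, some code $\{0,1\}^k\to\{0,1\}^{c_0k}$ corrects every pattern of at most $\delta_0c_0k$ errors.
\end{fact}

\subsection{Committees}

A \emph{committee} is a list of processors, possibly with repetitions. Its entries are called \emph{seats}. When a majority is taken over a committee, each member counts once for each seat that it holds.

\begin{fact}[Bipartite Ramanujan multigraphs \cite{MSS}]\label{f:ram}
For all $s\ge1$ and $d\ge3$ there is an $s\times s$ matrix $M$ of nonnegative integers, with all row and column sums equal to $d$, such that $\|Mv\|_2\le2\sqrt{d-1}\,\|v\|_2$ for every $v$ orthogonal to the all-ones vector.
\end{fact}

Such matrices can be computed in polynomial time \cite{Cohen}. The next lemma is the standard sampling property of expanders.

\begin{lemma}\label{lm:comm}
For all $s\ge1$ and $d\ge3$ there are lists $K_1,\dots,K_s$, each with $d$ seats filled from $[1:s]$, such that:

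(a) each $u\in[1:s]$ holds exactly $d$ seats in total, at least one of them in $K_u$;

(b) for every $X\subseteq[1:s]$ with $|X|\le2s/5$, at most $100s/d$ of the lists have half or more of their seats in $X$.
\end{lemma}
\begin{proof}
Take $M$ from Fact~\ref{f:ram}. By Hall's theorem its rows can be permuted so that the diagonal is positive. Give $i$ exactly $M_{u,i}$ seats in $K_u$. This proves (a). For (b), put $\mu=|X|/s$ and $v=\mathbf 1_X-\mu\mathbf 1$. Then $\|v\|_2^2=\mu(1-\mu)s\le s/4$, so $\|Mv\|_2^2\le ds$. If $K_u$ has at least $d/2$ seats in $X$, then $(Mv)_u\ge d/2-2d/5=d/10$. At most $ds/(d/10)^2=100s/d$ indices $u$ can satisfy this.
\end{proof}

We call $K_1,\dots,K_s$ the \emph{$(s,d)$-committees}, and use them on any ordered set of size $s$.

\subsection{What could go wrong?}

The following examples motivate the design. They are not used in the proofs.

\subsubsection{Attack example: violating validity}
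Let everybody send its message to everybody, and then run COOL once on the vectors received. The cost is near quadratic. But one dishonest sender can make the honest vectors differ in its own entry. COOL may then return its default value, and all honest entries are lost.

\subsubsection{Attack example: violating consistency}
Let small committees agree internally and then combine their results. At $n=3t+1$, a representative committee has a dishonest fraction close to one third, on either side of it. Many committees may therefore fail to be good, and their honest members may end up with different results. Lemma~\ref{lm:comm} promises only that most committees have an honest majority.

\subsection{What are the challenges?}

The members of a committee can detect a disagreement by forwarding what they received. To act on it, all processors have to learn of the dispute. Announcing up to $t$ disputes by separate broadcasts is cubic again, while announcing them together is an instance of IC. We therefore need a cheap way to announce $n$ short notes with a few errors, and an elimination rule that survives these errors.

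\section{CLIC: coded interactive consistency protocol}\label{sec:clic}

We describe CLIC for PBA with $n=3t+1$. Larger $n$, and IC itself, are handled at the end of this section. With $\delta_0$ from Fact~\ref{f:code}, fix the absolute constants
\begin{equation}\label{eq:const}
\eta=\frac{\delta_0}{30},\qquad d=\Bigl\lceil\frac{200}{\eta}\Bigr\rceil,\qquad \rho=\frac{\eta}{24d},\qquad \varepsilon=\frac{\rho}{30d^2}.
\end{equation}

CLIC has two subprotocols. \Post\ is a public board that misquotes at most $\varepsilon n$ honest processors. \Inner\ solves PBA when at most an $\eta$ fraction of its participants are dishonest. It is run by virtual processors, each played by a committee of $d$ seats. The processors maintain a common \emph{active set} $\Ac$, initially $[1:n]$, and make repeated \emph{attempts} as in Algorithm~\ref{alg}.

\begin{algorithm}[h]
\caption{CLIC for PBA with $n=3t+1$}\label{alg}
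\begin{algorithmic}[1]
\State $\Ac\gets[1:n]$.
\Loop
\State \emph{Phase 1:} Committees formed from $\Ac$ emulate \Inner, starting from the original inputs.
\State \emph{Phase 2:} All $n$ processors run \Post\ to publish complaints.
\If{fewer than $\rho n$ well-formed complaints appear} leave the loop. \EndIf
\State \emph{Phase 3:} Run \Post\ again to locate disjoint disputes, and remove them from $\Ac$.
\EndLoop
\State \emph{Phase 4:} Run $\Calibrate(\Ac)$ on the emulated outputs, and output the result.
\end{algorithmic}
\end{algorithm}

\subsection{Subprotocol \Post: publish notes with few errors}

Each of the $n$ processors has a \emph{note} of $\lambda$ bits and sends it to everybody. Let $w_i=(w_i[1],\dots,w_i[n])$ be the notes received by processor $i$. The processors then run $\Rough([1:n])$ on these vectors. The output is called the \emph{board}. An honest processor is \emph{misquoted} if its entry on the board is not its note. Put
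\begin{equation}\label{eq:D}
D=\Bigl\lceil\frac{400\lceil\log n\rceil}{\varepsilon}\Bigr\rceil,\qquad g=\frac{200n}{D},\qquad\text{so that}\quad 2g\lceil\log n\rceil\le\varepsilon n .
\end{equation}

$\Rough(\Sc)$ is run by a group $\Sc$ of size $s$, each of whose members $i$ holds a vector $w_i$ of $n$ notes. If $s=1$, the only member outputs its vector. Otherwise let $\tau=\lceil s/3\rceil-1$ and $h=\lceil\log s\rceil$. Assign the $n$ coordinates cyclically to the $(s,D)$-committees on $\Sc$. The members of the committee assigned to coordinate $a$ are the \emph{relays} of $a$. There are five steps, and the first two are performed for all coordinates $a$ in parallel.

\emph{1) Filter:} Each $i\in\Sc$ sends $w_i[a]$ to the relays of $a$. A relay answers all of $\Sc$ with $\sigma$ if at least $s-\tau$ members sent it $\sigma$, and with $\bot$ if there is no such $\sigma$. Processor $i$ lets $w'_i[a]$ be the answer given by more than half of the seats, or $\bot$ if there is none.

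\emph{2) Propose and lock:} Each $i\in\Sc$ sends $w'_i[a]$ to the relays of $a$. A relay picks a most frequent value $\sigma\ne\bot$ among those received, or zero if there is none. It answers all of $\Sc$ with $\sigma$ and a flag, which is $1$ exactly when at least $s-\tau$ members sent it $\sigma$. Processor $i$ lets $p_i[a]$ be the majority, over the seats, of the values answered. It \emph{locks} $a$ if more than half of the seats sent the flag $1$.

\emph{3) Recurse:} Split $\Sc$ into fixed halves $\Sc_1$ and $\Sc_2$, of sizes $\lceil s/2\rceil$ and $\lfloor s/2\rfloor$. Both halves run \Rough, in parallel, with the vectors $p_i$ as inputs.

\emph{4) Agree on two candidates:} Run $\Transfer(\Sc_1,\Sc)$ and $\Transfer(\Sc_2,\Sc)$ on the outputs of the halves. Call the results $z_1$ and $z_2$.

\emph{5) Vote:} Let $\Delta_i(z)$ be the number of coordinates $a$ that $i$ has locked and for which $z[a]\ne p_i[a]$. Processor $i$ votes $1$ if $\Delta_i(z_1)\le(2h-1)g$, and $0$ otherwise. The group runs COOL on the votes. It outputs $z_1$ if the result is $1$, and $z_2$ otherwise.

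\begin{remark}
Each relay hears from all of $\Sc$, so it applies the exact threshold $s-\tau$. The committee only passes on the outcome, and for that an honest majority is enough. Nothing is guaranteed in Steps 1 and 2 for the few coordinates with a bad committee. Step~4 makes the candidates common on those coordinates too, and coding lets it do so for the whole vector at once.
\end{remark}

\subsection{Subprotocol \Inner: agree when faults are rare}

We first define $\Merge$, for a group of $s=2^h$ processors holding PBA inputs. For $0\le r\le h$, cut the group into $s_r=s/2^r$ consecutive \emph{level-$r$ blocks} of size $2^r$. The level-$0$ value of a processor is its input. For $r=0,\dots,h-1$, form the $(s_r,1000)$-committees $K_1,\dots,K_{s_r}$ on the set of level-$r$ blocks. For each $u\in[1:s_{r+1}]$ and each seat of $K_u$, in parallel, the block in that seat sends its level-$r$ value by \Transfer\ to the $u$th level-$(r+1)$ block. Each member of the receiving block takes $\Maj$ of the $1000$ results as its level-$(r+1)$ value. The output is the level-$h$ value.

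\Inner\ is run by $N$ processors. Let $N'$ be the largest power of two that is at most $N$, and let $q$ be the largest power of two that is at most $\log 2N'$. Then $q$ divides $N'$. Split the first $N'$ processors into $q$ \emph{columns} of size $N'/q$.

\emph{1) Encode each instance:} A processor pads its value for instance $a$ to $q\lceil\ell_a/q\rceil$ bits, encodes it by Fact~\ref{f:code}, and cuts the codeword into $q$ equal pieces. A member of column $e$ keeps only the $e$th piece of each instance.

\emph{2) Merge:} Each column runs \Merge\ on these vectors of $m$ pieces, treating each piece as one instance.

\emph{3) Decode:} Each column sends its result to all $N$ processors by \Transfer. For each instance, a processor concatenates the $q$ pieces, decodes, and drops the padding. It outputs zero for that instance if decoding fails.

The columns work in parallel in Steps 2 and 3.

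\begin{remark}
\Merge\ moves its values once per level, which costs a factor $\log N$. Step~1 makes long values shorter by the same factor. For an instance that is not unanimous, the $q$ pieces may be far from any codeword. This does no harm, since everybody decodes the same pieces and any common output is valid.
\end{remark}

\subsection{Phase 1: emulate virtual processors}

Let $N=|\Ac|$, and let $K_u$, $u\in\Ac$, be the $(N,d)$-committees on $\Ac$. Each member of $K_u$ keeps its own \emph{replica} of virtual processor $u$ of \Inner. Replicas are fed through the following two-round procedure.

$\Share$: Every member of $K_u$ has a string of a prescribed length and sends it to all members. Every member then forwards all the strings it received to all members. A member's \emph{list} consists of the strings it received in the first round, one for each seat.

\emph{1) Set the inputs:} Each committee runs \Share\ on the inputs $x_i$ of its members. Each member gives $\Maj$ of its list to its replica as input.

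\emph{2) Emulate each round of \Inner:} For all $u$ and $v$, each member of $K_u$ sends to each member of $K_v$ the message that its replica addresses to $v$. Each member of $K_v$ takes, for every $u$, the majority over the seats of $K_u$, and concatenates the results. Committee $K_v$ runs \Share\ on these concatenations. For every $u$, a member then takes the majority of the $u$-parts of its list, and delivers this to its replica as the message from $u$.

At the end, processor $u\in\Ac$ lets $y_u$ be the output of its replica of virtual processor $u$. It has such a replica by Lemma~\ref{lm:comm}(a).

\subsection{Phase 2: publish complaints}

Let $i,j,k$ be members of $K_u$, not necessarily distinct. Let $T^u_{i\to j}$ be the concatenation, over all calls of \Share\ by $K_u$ in this attempt, of the strings that $j$ received from $i$ in the first round. Let $T^u_{i\to j\to k}$ be the concatenation of the copies of these strings that $k$ received from $j$ in the second round. For fixed $u$ all these transcripts have the same, publicly known, length. By construction,
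\begin{align}
T^u_{i\to j}&=T^u_{i\to i}&&\text{if $i$ and $j$ are honest,}\label{eq:T1}\\
T^u_{i\to j\to k}&=T^u_{i\to j}&&\text{if $j$ and $k$ are honest.}\label{eq:T2}
\end{align}
We say that $k$ \emph{has the complaint} $(u,i,j,p)$ if $T^u_{i\to k}$ and $T^u_{i\to j\to k}$ differ in bit $p$.

All $n$ processors, active or not, run \Post. A processor's note is its lexicographically first complaint, or the zero string if it has none. An entry $(u,i,j,p)$ in position $k$ of the board is \emph{well formed} if $u\in\Ac$, the processors $i,j,k$ are members of $K_u$, and $p$ is a position in the transcripts of $K_u$. If fewer than $\rho n$ entries are well formed, the processors go to Phase~4. Otherwise they go to Phase~3.

\subsection{Phase 3: locate and remove disputes}

\emph{1) Select:} Scan the well-formed entries in order of $k$. Select an entry if its set $\{i,j,k\}$ is disjoint from the sets of the entries selected so far.

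\emph{2) Publish one bit:} All $n$ processors run \Post\ with one-bit notes. For each selected entry, the notes of $i$, $j$ and $k$ are bit $p$ of $T^u_{i\to i}$, $T^u_{i\to j}$ and $T^u_{i\to k}$, respectively. All other notes are $0$. Let $\pi$ be the resulting board.

\emph{3) Remove:} The \emph{dispute} of a selected entry is the set
\begin{equation}\label{eq:dispute}
\begin{cases}
\{j,k\}&\text{if }\pi[j]=\pi[k],\\
\{i,j\}&\text{if }\pi[j]\ne\pi[k]\text{ and }\pi[i]\ne\pi[j],\\
\{i,k\}&\text{if }\pi[j]\ne\pi[k]\text{ and }\pi[i]\ne\pi[k].
\end{cases}
\end{equation}
Exactly one case applies, and a dispute has one or two elements. All disputes are removed from $\Ac$, and a new attempt begins.

\begin{remark}
A misquotation can cause two honest processors to be removed, so $\Ac$ need not stay good. We will show that its dishonest fraction stays at most $2/5$, which is all that Phases 1 and 4 need. \Post\ does need a good group, and for this reason it is always run by all $n$ processors.
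\end{remark}

\subsection{Phase 4: calibrate and output}

The processors run $\Calibrate(\Ac)$ on the strings $y_u$, $u\in\Ac$. Each outputs the result and stops.

\subsection{Provable performance of CLIC}

The analysis rests on four lemmas, which are proved in Section~\ref{sec:analysis}.

\begin{lemma}\label{lm:post}
In \Post, all honest processors obtain the same board, and at most $\varepsilon n$ of them are misquoted. The cost is $O(n^2\lambda\log^2n)$ and there are $O(n)$ rounds.
\end{lemma}

By induction on the attempts, the honest processors therefore agree on $\Ac$, on the selected entries and their disputes, and on when to go to Phase~4.

\begin{lemma}\label{lm:inner}
\Inner\ solves PBA in every execution in which at most $\eta N$ of its $N$ processors are dishonest. Its cost is $O(NL+Nm\log2N+N^2\log^22N)$ and it has $O(N)$ rounds.
\end{lemma}

\begin{lemma}\label{lm:elim}
At the start of every attempt, $|\Ac|>n/6$ and $|\Ac\cap\Fc|\le2|\Ac|/5$. Phase~3 is executed fewer than $1/(24\varepsilon)$ times.
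\end{lemma}

\begin{lemma}\label{lm:final}
Let $\Vc$ be a box containing all honest inputs. When Phase~4 begins, there is a vector $y\in\Vc$ such that more than half of the members $u$ of $\Ac$ are honest and have $y_u=y$.
\end{lemma}

Together they give the following.

\begin{lemma}\label{lm:perf}
For $n=3t+1$, CLIC is an error-free PBA protocol with $O(n)$ rounds and $O(nL+nm\log n+n^2\log^3n)$ bits.
\end{lemma}
\begin{proof}
By Lemma~\ref{lm:elim} there are $O(1)$ attempts, which gives termination. By Lemmas~\ref{lm:final} and~\ref{lm:transfer}(b), all honest processors output the same vector, and it lies in every box containing the honest inputs. This gives consistency and validity.

Let $C$ be the cost of \Inner\ in an attempt. In Phase~1, each bit of \Inner\ is sent at most $d^2$ times between committees and at most $d^2+d^3$ times in \Share. Setting the inputs costs at most $N(d^2+d^3)L$. So Phase~1 costs $O(C+nL)$. It uses two rounds for the inputs and three for each round of \Inner.

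A transcript has at most $L+C$ bits, which is polynomial in $nL$. A complaint therefore fits in $\lambda=O(\log nL)$ bits, and Phases~2 and~3 cost $O(n^2\log^2n\log nL)$. If $L\le n^2$, this is $O(n^2\log^3n)$. If $L>n^2$, it is $O(n\sqrt L\log^3L)=O(nL)$. Phase~4 costs $O(nL+n^2\log n)$. Every phase has $O(n)$ rounds. Substituting $C$ from Lemma~\ref{lm:inner} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pba}]
The first $3t+1$ processors run the protocol of Lemma~\ref{lm:perf} among themselves. This takes $O(t)$ rounds and $O(tL+tm\log t+t^2\log^3t)$ bits. An instance that is unanimous among all honest processors is unanimous among the honest members of this group, so the result $y$ is valid. The $i$th member then sends to everybody the $i$th symbol of $y$ in the Reed--Solomon code of length $3t+1$. This takes $O(nL+nt\log t)$ bits. At most $t$ symbols are wrong, so every honest processor decodes $y$.
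\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ic}]
Every processor sends its message to everybody, which takes at most $n^2\ell$ bits. Let $x_i[a]$ be what $i$ received from processor $a$. Apply Theorem~\ref{thm:pba} with $m=n$ and $L=n\ell$. If $a$ is honest, instance $a$ is unanimous, so the $a$th output entry is the message of $a$.
\end{proof}

\section{Analysis of termination, consistency and validity of CLIC}\label{sec:analysis}

\subsection{Proof of Lemma~\ref{lm:post}}

Consider a call $\Rough(\Sc)$ in which $\Sc$ is good and $s\ge2$. Then $\Sc$ has at most $\tau$ dishonest members, and $s\ge3\tau+1$. Call a coordinate \emph{reliable} if more than half of the seats of its committee are honest. By Lemma~\ref{lm:comm}(b), at most $100s/D$ committees lack an honest majority. Each serves at most $\lceil n/s\rceil\le2n/s$ coordinates. Hence at most $g$ coordinates are unreliable.

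\begin{lemma}\label{lm:lock}
Let $\Sc$ be good and let $a$ be reliable.

(a) If $w_i[a]=\sigma$ for all honest $i\in\Sc$, then every honest $i\in\Sc$ locks $a$ and has $p_i[a]=\sigma$.

(b) If some honest member locks $a$, then all honest $i\in\Sc$ have the same $p_i[a]$.
\end{lemma}
\begin{proof}
(a) In Step~1, each honest relay receives $\sigma$ at least $s-\tau$ times and answers $\sigma$. So $w'_i[a]=\sigma$ for all honest $i$. In Step~2, each honest relay therefore answers $\sigma$ with flag $1$.

(b) Two subsets of $\Sc$ of size at least $s-\tau$ share at least $s-2\tau\ge\tau+1$ members, one of which is honest. So honest relays never give two different non-$\bot$ answers in Step~1. Any majority of the seats includes an honest seat. Hence the values $w'_i[a]$ of the honest members include at most one value other than $\bot$.

If an honest member locks $a$, then in Step~2 some honest relay received a value $\sigma\ne\bot$ from at least $s-\tau$ members. At least $\tau+1$ of them are honest. Every honest relay thus receives $\sigma$ at least $\tau+1$ times. It receives any other non-$\bot$ value only from dishonest members, so at most $\tau$ times. All honest relays therefore answer $\sigma$, and $p_i[a]=\sigma$ for all honest $i$.
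\end{proof}

Say that a vector $z$ \emph{loses} coordinate $a$ in a call $\Rough(\Sc)$ if all honest members of $\Sc$ enter the call with the same value at $a$, and $z[a]$ differs from that value.

\begin{lemma}\label{lm:rough}
If $\Sc$ is good, its honest members obtain the same vector from $\Rough(\Sc)$, and this vector loses at most $2g\lceil\log s\rceil$ coordinates.
\end{lemma}
\begin{proof}
We use induction on $s$. The case $s=1$ is clear, so let $s\ge2$ and $h=\lceil\log s\rceil$. By Lemma~\ref{lm:transfer}(a) and Fact~\ref{f:cool}, the honest members agree on $z_1$, on $z_2$ and on the result of the vote. So they have a common output $z$.

We first show that, for $e\in\{1,2\}$,
\begin{equation}\label{eq:goodhalf}
\Sc_e\text{ is good}\quad\Longrightarrow\quad\Delta_i(z_e)\le(2h-1)g\ \text{ for every honest }i\in\Sc .
\end{equation}
We have $|\Sc_e|\le2^{h-1}$. By induction, the honest members of $\Sc_e$ have a common output, which loses at most $2(h-1)g$ coordinates in their call. By Lemma~\ref{lm:transfer}(a), this output is $z_e$. Let $a$ be a reliable coordinate counted by $\Delta_i(z_e)$. Since $i$ has locked $a$, Lemma~\ref{lm:lock}(b) shows that all honest members of $\Sc_e$ entered their call with the value $p_i[a]$ at $a$. So $z_e$ loses $a$ in that call. Adding at most $g$ unreliable coordinates gives \eqref{eq:goodhalf}.

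Next we show that some honest $i\in\Sc$ has $\Delta_i(z)\le(2h-1)g$. If the result of the vote is $1$, then $z=z_1$, and some honest $i$ voted $1$ by the validity of COOL. This $i$ has the required property. If the result is $0$, then $z=z_2$ and some honest member voted $0$. By \eqref{eq:goodhalf}, $\Sc_1$ is not good. Since $\Sc$ is good, $\Sc_2$ must be good, and \eqref{eq:goodhalf} applies to $z_2$.

Fix such an $i$. By Lemma~\ref{lm:lock}(a), every reliable coordinate that $z$ loses in the present call is counted by $\Delta_i(z)$. So $z$ loses at most $(2h-1)g+g=2hg$ coordinates.
\end{proof}

The group $[1:n]$ is good, and the coordinate of an honest processor holds its note in all honest vectors $w_i$. By Lemma~\ref{lm:rough} and \eqref{eq:D}, the board is common and misquotes at most $\varepsilon n$ honest processors.

It remains to count. In a call of size $s$, good or not, Steps 1 and 2 cost $O(snD\lambda)$. Steps 4 and 5 cost $O(sn\lambda+s^2\log2s)$, which is also $O(snD\lambda)$. The groups at one depth of the recursion are disjoint, and there are $O(\log n)$ depths. The total is $O(n^2D\lambda\log n)=O(n^2\lambda\log^2n)$. A call adds $O(s)$ rounds to those of its halves, which run in parallel, so there are $O(n)$ rounds. This proves Lemma~\ref{lm:post}.

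\subsection{Proof of Lemma~\ref{lm:inner}}

\begin{lemma}\label{lm:merge}
Suppose that $s=2^h$ processors run \Merge, that at most $s/15$ of them are dishonest, and that the honest inputs lie in a box $\Vc$. Then the honest processors output the same vector, and it lies in $\Vc$. For inputs of $B$ bits, \Merge\ has cost $O((sB+s^2)\log2s)$ and $O(s)$ rounds.
\end{lemma}
\begin{proof}
Call a level-$r$ block \emph{correct} if it is good and its honest members have a common level-$r$ value lying in $\Vc$. We claim that at most $2s_r/5$ level-$r$ blocks are incorrect. This holds for $r=0$. Assume it for some $r<h$.

A level-$(r+1)$ block that is not good has at least $2^{r+1}/3$ dishonest members. So there are at most $(s/15)/(2^{r+1}/3)=s_{r+1}/5$ such blocks. By Lemma~\ref{lm:comm}(b), at most $s_r/10=s_{r+1}/5$ of the lists $K_u$ have incorrect blocks in half or more of their seats.

Take a level-$(r+1)$ block affected by neither exception. By Lemma~\ref{lm:transfer}(a), its honest members obtain the same $1000$ vectors, and more than half of these lie in $\Vc$. By \eqref{eq:maj}, the block is correct. This proves the claim. Since $s_h=1$, the only block of level $h$ is correct.

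Reaching level $r$ takes $1000s_r$ parallel transfers. Together they cost $O(sB+s2^r\log2s)$ and take $O(2^r)$ rounds. Summing over $r\le h$ gives the stated bounds.
\end{proof}

Now consider \Inner, and let $s=N'/q$. Call a column \emph{clean} if it has at most $s/15$ dishonest members. Since $N<2N'$, the number of columns that are not clean is at most
\[
\frac{\eta N}{s/15}\le30\eta q=\delta_0q .
\]
The whole group of $N$ processors is good. By Lemma~\ref{lm:transfer}(a), all honest processors obtain the same string from each column, clean or not. So they output the same vector.

Suppose that all honest processors hold $\sigma$ in instance $a$. By Lemmas~\ref{lm:merge} and~\ref{lm:transfer}(a), the piece that a clean column $e$ delivers for this instance is the $e$th piece of the codeword of $\sigma$. Thus at most a $\delta_0$ fraction of the bits of that codeword are wrong, and decoding returns $\sigma$.

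A vector of pieces has $B=c_0\sum_a\lceil\ell_a/q\rceil\le c_0(L/q+m)$ bits, and $q=\Theta(\log2N)$. The $q$ runs of \Merge\ cost $O((NB+N^2)\log2N)$ in total. The $q$ transfers cost $O(qNB+qN^2\log2N)$. The sum is $O(NL+Nm\log2N+N^2\log^22N)$, and there are $O(N)$ rounds. This proves Lemma~\ref{lm:inner}.

\subsection{Proof of Lemma~\ref{lm:elim}}

\begin{lemma}\label{lm:dispute}
Each execution of Phase~3 removes at least $10\varepsilon n$ pairwise disjoint disputes. At least four fifths of them contain a dishonest processor.
\end{lemma}
\begin{proof}
A processor belongs to at most $d$ committees, so it shares a committee with at most $d^2$ processors, itself included. It lies in the set $\{i,j,k\}$ of a well-formed entry only if it shares a committee with $k$. As each $k$ has one entry, a processor lies in at most $d^2$ of these sets. Each selected set therefore meets the sets of at most $3d^2$ well-formed entries. Every well-formed entry has a set that meets a selected one. Hence the number $Q$ of selected entries satisfies
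\[
Q\ge\frac{\rho n}{3d^2}=10\varepsilon n .
\]

The two calls of \Post\ in the attempt misquote at most $2\varepsilon n\le Q/5$ honest processors in total. The selected sets are disjoint, so at least $4Q/5$ of them contain no misquoted processor. Take such a set, and suppose that its dispute is entirely honest.

In the first case of \eqref{eq:dispute}, $j$ and $k$ are honest. Since $k$ was not misquoted, it really has the complaint on the board. By \eqref{eq:T2},
\[
\pi[k]=T^u_{i\to k}[p]\ne T^u_{i\to j\to k}[p]=T^u_{i\to j}[p]=\pi[j],
\]
contrary to the condition of that case. In the second case, $i$ and $j$ are honest, and \eqref{eq:T1} gives $\pi[i]=\pi[j]$, again a contradiction. The third case is the same with $k$ in place of $j$. So the dispute contains a dishonest processor.
\end{proof}

Let $E$ be the number of disputes removed before a given attempt. They are pairwise disjoint, because each consisted of processors that were still active. By Lemma~\ref{lm:dispute},
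\[
0\le|\Ac\cap\Fc|\le t-\frac{4E}{5}<\frac n3-\frac{4E}5,\qquad |\Ac|\ge n-2E .
\]
The first chain gives $E<5n/12$, and so $|\Ac|>n/6$. Moreover,
\[
|\Ac\cap\Fc|<\frac n3-\frac{4E}{5}<\frac25(n-2E)\le\frac25|\Ac| .
\]
Each execution of Phase~3 adds at least $10\varepsilon n$ to $E$. There are therefore fewer than $(5n/12)/(10\varepsilon n)=1/(24\varepsilon)$ executions. This proves Lemma~\ref{lm:elim}.

\subsection{Proof of Lemma~\ref{lm:final}}

Consider the last attempt, and let $N=|\Ac|$. Call a virtual processor $u$ \emph{sound} if more than half of the seats of $K_u$ are honest and no honest member of $K_u$ has a complaint at the end of Phase~1.

\emph{Step (a): At most $\eta N$ virtual processors are unsound.} By Lemmas~\ref{lm:elim} and~\ref{lm:comm}(b), at most $100N/d\le\eta N/2$ committees lack an honest majority. An honest processor with a complaint either has a well-formed entry on the board or is misquoted. So there are fewer than $\rho n+\varepsilon n\le2\rho n$ such processors. They belong to at most $2\rho dn=\eta n/12<\eta N/2$ committees, where we used $N>n/6$.

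\emph{Step (b): The honest replicas of a sound $u$ are identical.} Let $j$ and $k$ be honest members of $K_u$, and let $i$ be any member. Since $k$ has no complaint, \eqref{eq:T2} gives
\[
T^u_{i\to k}=T^u_{i\to j\to k}=T^u_{i\to j}.
\]
So $j$ and $k$ have the same list in every call of \Share\ by $K_u$. A replica's input and incoming messages are functions of these lists, and \Inner\ is deterministic. The two replicas thus have the same state at all times. Their input lies in $\Vc$ by \eqref{eq:maj}, because more than half of the entries of the first list are honest inputs.

\emph{Step (c): Messages between sound virtual processors arrive intact.} Let $u$ and $v$ be sound, and fix a round of \Inner. By Step~(b), all honest members of $K_u$ send the same message $w$ to the members of $K_v$. They hold more than half of the seats of $K_u$, so every honest member of $K_v$ puts $w$ in the $u$-part of the string that it shares. The honest members of $K_v$ hold more than half of its seats, so each of them delivers $w$ to its replica.

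\emph{Step (d): Conclusion.} By Steps (b) and (c), the common replicas of the sound virtual processors form an execution of \Inner. In this execution the unsound virtual processors are the dishonest ones, and the message from an unsound $u$ to a sound $v$ is whatever was delivered to the common replica of $v$. Soundness is determined only after the run, but this does not matter, since Lemma~\ref{lm:inner} holds for every execution.

By Step~(a) and Lemma~\ref{lm:inner}, the sound virtual processors output one vector $y$. Their inputs lie in $\Vc$, so $y\in\Vc$. We have $y_u=y$ whenever processor $u$ is honest and virtual processor $u$ is sound. The number of such $u$ is at least $N-2N/5-\eta N$, which exceeds $N/2$ because $\eta<1/30$. This proves Lemma~\ref{lm:final}.

\section{The extension of CLIC to other validity conditions}\label{sec:ext}

\subsection{Proof of Theorem~\ref{thm:all}}

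That solvable agreement problems reduce to IC is known \cite{All}; we include a short argument. Let $\Pi$ be a deterministic error-free protocol for the problem. The processors run IC on their inputs. Each then simulates $\Pi$ locally on the agreed input vector, with all $n$ simulated processors following the code. The simulated execution is fault free, so it has a single decision, and every honest processor outputs that decision. The same execution is also a legal one in which the processors of $\Fc$ are dishonest and the others hold their true inputs. The decision is therefore admissible. The only communication is that of Theorem~\ref{thm:ic}.

\subsection{Proof of Theorem~\ref{thm:ca}}

A finite convexity space is a set of points, here encoded as $L$-bit strings, with a family of \emph{convex} subsets. The family contains the whole space and the empty set, and is closed under intersection. The space has \emph{Helly number at most two} if every family of pairwise intersecting nonempty convex sets has a common point. Examples are the intervals of an ordered set, the subtrees of a tree, and products of these. In \emph{convex agreement}, the common output must lie in every convex set that contains the honest inputs. For integers, \cite{GLW} achieves $t<n/3$ with $O(nL+\kappa n^2\log^2n)$ bits by using a hash function. For general spaces of Helly number two, the signature-free protocol of \cite{DGP} needs a hash function and $t<n/(3+\gamma)$.

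Given a list of $L$-bit strings, consider the convex sets that contain more than half of its entries. Any two of them intersect, so they have a common point. Redefine $\Maj$ of the list to be the first such point, or a fixed point of the space if there is no such set. Then \eqref{eq:maj} holds for every convex $\Vc$. The proof of Lemma~\ref{lm:merge} uses nothing else about boxes, so that lemma holds for convex sets.

Replace \Inner\ by the following protocol. The first $N'$ processors run \Merge\ on their unencoded inputs, and then send the result to all $N$ processors by \Transfer. If at most $\eta N$ processors are dishonest, then $\eta N\le N'/15$ shows that the output is common and lies in every convex set containing the honest inputs. The cost is $C=O((NL+N^2)\log2N)$, and there are $O(N)$ rounds.

Lemmas~\ref{lm:post} and~\ref{lm:elim} do not depend on the validity condition. The proof of Lemma~\ref{lm:final} uses only \eqref{eq:maj} and the guarantee just stated, so it holds for convex $\Vc$. For $n=3t+1$, the count in Lemma~\ref{lm:perf} now gives $O(nL\log n+n^2\log^3n)$ bits. For larger $n$, let the first $3t+1$ processors run the protocol and distribute the result as in the proof of Theorem~\ref{thm:pba}. A convex set containing all honest inputs contains those of this group, so the result is valid. The total is $O(nL+tL\log t+nt\log t+t^2\log^3t)$ bits.

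\section{Conclusion}\label{sec:concl}

We have shown that error-free interactive consistency can be achieved deterministically with optimal resilience, $O(t)$ rounds and $O(n^2\ell+nt\log t+t^2\log^3t)$ bits. This determines the communication complexity exponent of IC for all parameters, and the communication complexity up to a constant factor for $\ell\ge\log^3t$. The same construction handles parallel BA, general validity conditions, and convex agreement in spaces of Helly number two. Two limitations remain. The constants in \eqref{eq:const} are very large, so the result is asymptotic and not practical. For one-bit messages and $t=\Theta(n)$, a factor $O(\log^3n)$ still separates the upper and lower bounds, and we do not know whether $O(n^2)$ bits suffice.

\end{document}
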